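# The sharp log-normal tail of the growth factor under partial pivoting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be the growth factor of Gaussian elimination with partial pivoting on an $n\times n$ standard Gaussian matrix. Spielman and Yu proved that $\Pr(\rho\ge x)\ge\exp(-710\log^2(x/\sqrt n)\log n)$. We remove the factor $\log n$, extend the range to $x=2^{n-o(n)}$, and determine the optimal constant by proving a matching upper bound. In particular, for every fixed $\varepsilon>0$,
$$\Pr(\rho\ge n^{1/2+\varepsilon})=\exp\Big(-(1+o(1))\frac{\varepsilon^2\log^2n}{2\log 2}\Big).$$

## 1. Introduction

Let $A$ be an $n\times n$ matrix with independent $N(0,1)$ entries. Gaussian elimination with partial pivoting (GEPP), in exact arithmetic, produces $PA=LU$. The growth factor is $\rho=\max|u_{ij}|/\max|a_{ij}|$, and always $\rho\le 2^{n-1}$. Logarithms are natural unless a base is shown.

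**Previous results.** The best known lower bound is due to Spielman and Yu [SY]. For $n\ge122$ and $x$ between $100\sqrt n\log n$ and roughly $(7/5)^{n/2}$, they prove
$$\Pr(\rho\ge x)\ge\exp\big(-710\log^2(x/\sqrt n)\,\log n\big).\tag{1}$$
In the other direction, Sankar [S] proved that $\rho\le n^{O(\log n)}$ with high probability, and Huang and Tikhomirov [HT] improved this to $n^{O(1)}$. Trefethen [T] showed that $\Pr(|u_{nn}|>n^{1/2+\varepsilon})$ decays faster than every power of $n$. Urschel [U] settled Trefethen's conjecture by proving that, for every $\alpha>0$, there is a $C_\alpha$ with
$$\Pr\big(\rho>\sqrt n\,e^{C_\alpha\sqrt{\log n}}\big)<n^{-\alpha}\quad\text{for large }n.\tag{2}$$

**New results.**

**Theorem 1.** There are absolute constants $C,m_0$ such that the following hold for all $n\ge2$ and real $m\ge m_0$.

**(a)** If $m\le n-3n^{0.99}$, then both $\Pr(\rho\ge2^m\sqrt{n/\log n})$ and $\Pr(|u_{nn}|\ge2^m\sqrt n)$ are at least
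$$2^{-m^2/2-Cm^{1.99}\log m}.$$

**(b)** $\Pr(\rho\ge2^m\sqrt{n/\log n})\le n\,2^{-m^2/2+Cm\log^2m}$.

**(c)** $\Pr(|u_{nn}|\ge2^m\sqrt n)\le2^{-m^2/2+Cm\log m}$.

**Corollary 2.**

1. For all sufficiently large $n$ and all $\sqrt n\log n\le x\le2^{n-3n^{0.99}}$,
$$\Pr(\rho\ge x)\ge\exp\big(-2\log^2(x/\sqrt n)\big).$$
2. If $n\to\infty$, $\log(x/\sqrt n)/\sqrt{\log n}\to\infty$ and $x\le2^{n-3n^{0.99}}$, then
$$\log\Pr(\rho\ge x)=-(1+o(1))\frac{\log^2(x/\sqrt n)}{2\log2}.$$
3. Inequality (2) holds for every $C_\alpha>\sqrt{2(\alpha+1)\log2}$ and fails for every $C_\alpha<\sqrt{2\alpha\log2}$.

*Proof.* Put $m=\log_2(x/\sqrt n)+\frac12\log_2\log n$ in Theorem 1. For item 1, use $m\le\frac32\log_2(x/\sqrt n)$ and $9/(8\log2)<2$. ∎

Thus, for large $n$, the factor $710\log n$ in (1) can be replaced by $2$, and in the range of item 2 by the optimal constant $1/(2\log2)+o(1)$. Item 3 shows that the factor $e^{\Theta(\sqrt{\log n})}$ in Urschel's theorem is necessary. We do not make $C$ and $m_0$ explicit. The factor $n$ in (b) leaves a gap for $\rho$ when $m=O(\sqrt{\log n})$; for $u_{nn}$ there is no such gap.

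**Outline.** The last row of $L^{-1}$ is normal to the first $n-1$ columns of $PA$. As Trefethen [T] observed, its entries, read backwards, are bounded by $1,1,2,4,\dots$. A random vector has $m$ given coordinates of relative sizes $2^{-1},\dots,2^{-m}$ with probability about $2^{-m^2/2}$. Section 3 shows that, given a suitable normal vector of this shape, making all the pivots comply costs only a further factor $e^{-o(m^2)}$. Sections 4 and 5 transplant this event into the last $m+o(m)$ steps of GEPP, with no loss depending on $n$. Section 6 proves the upper bounds.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants, and "large" means larger than an absolute constant. We write $|\cdot|$ for Euclidean length, $\|\cdot\|$ for operator norm, $\|\cdot\|_F$ for Frobenius norm, and $\gamma$ for standard Gaussian measure in any dimension. Null events, such as ties, are ignored.

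### Standard tools

**(T1)** [DS] For a $p\times q$ standard Gaussian matrix with $p\ge q$, each of the bounds $s_{\max}\le\sqrt p+\sqrt q+t$ and $s_{\min}\ge\sqrt p-\sqrt q-t$ fails with probability at most $e^{-t^2/2}$.

**(T2)** [LM] For $Z\succeq0$ and standard Gaussian $g$, with probability at least $1-2e^{-t}$,
$$|g^TZg-\operatorname{tr}Z|\le2\|Z\|_F\sqrt t+2\|Z\|t.$$

**(T3)** [DG] Let $0<\epsilon<1$. Projection onto a uniform $k$-dimensional subspace of $\mathbb R^p$ multiplies the squared length of a fixed vector by a factor in $(1\pm\epsilon)k/p$, except with probability $2e^{-c\epsilon^2k}$.

**(T4)** (Gromov–Milman; see [M, Ch. 5].) If $f$ is 1-Lipschitz on $(SO(D),\|\cdot\|_F)$, then $\Pr(|f-\mathbb Ef|\ge t)\le2e^{-cDt^2}$ under Haar measure.

**(T5)** If $p\ge2$ and $\epsilon$ is a uniform sign independent of $(a,b)$, then
$$\|a+\epsilon b\|_{L^p}^2\le\|a\|_{L^p}^2+p\|b\|_{L^p}^2.$$
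This is Bonami's two-point inequality [B] followed by Minkowski's inequality.

**(T6)** (A variant of the comparison lemma in [SY].) If $\Sigma$ is a $p\times p$ covariance matrix with condition number at most $\kappa$, every cone $\mathcal C$ has $N(0,\Sigma)$-measure at most $\kappa^{p/2}\gamma(\mathcal C)$. To see this, rescale so that $\kappa^{-1}I\preceq\Sigma\preceq I$ and compare densities.

For a $d\times d$ matrix $X$ with singular values $s_i$, and for $\lambda>0$, put
$$\varphi_\lambda(X)=\sum_i\log(s_i^2+\lambda),\qquad \nu_\lambda(X)=\sum_i\frac{\lambda}{s_i^2+\lambda}.$$
Each summand is $\lambda^{-1/2}$-Lipschitz in $s_i$. By Mirsky's inequality, both functions are therefore $\sqrt{d/\lambda}$-Lipschitz in Frobenius norm. Since $\log(1+u)\le\frac u{1+u}(1+\log(1+u))$,
$$\varphi_\lambda(X)-\log\det(XX^T)\le\nu_\lambda(X)\big(1+\log(1+\lambda\|X^{-1}\|^2)\big).\tag{3}$$

### The covariance process

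Rows keep their original labels. Let $\mathcal F_k$ be generated by the first $k$ columns of $A$. After $k$ steps, the remaining block is $E_kA[:,k+1{:}n]$. Here $E_k$ is an $\mathcal F_k$-measurable $(n-k)\times n$ matrix that annihilates the first $k$ columns of $A$ and equals the identity on the unpivoted coordinates. As in [SY], given $\mathcal F_k$ the remaining columns are independent $N(0,\Sigma_k)$ vectors, where $\Sigma_k=E_kE_k^T$.

Let $S_d$ be the set of $d$ rows left after $n-d$ steps, listed in increasing order. Let $W_d$ be the orthogonal complement of the first $n-d$ columns, and let $\Pi_d$ be the orthogonal projection onto it. The rows of $E_{n-d}$ form a basis of $W_d$, so $\Pi_d=E_{n-d}^T\Sigma_{n-d}^{-1}E_{n-d}$. Hence
$$\Gamma_d:=n\Sigma_{n-d}^{-1}=n\,\Pi_d[S_d,S_d].\tag{4}$$

## 3. Nearly maximal growth in dimension $d$

The *flag* of a matrix $Y$ of full column rank is the chain of spans of its initial columns. If the leading principal minors of $Y$ are nonzero, let $L(Y)$ be its unit lower trapezoidal factor under elimination *without* pivoting. We call the entries below its diagonal *multipliers*.

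Column $k$ of $L(Y)$ is the unique vector in the span of the first $k$ columns of $Y$ whose first $k$ entries are $0,\dots,0,1$. So $L(Y)$ depends only on the flag. The flag of a standard Gaussian matrix is uniformly distributed.

**Lemma 3.** For large $N$, with probability at least $e^{-N^{1.9}}$, all multipliers of an $N\times N$ standard Gaussian matrix have absolute value at most $N^{-1/3}$.

*Proof.* We use a form of Hurwitz's parametrization of Haar measure. For $2\le j\le N$, take independent standard Gaussian vectors $w_j\in\mathbb R^j$, and put $R_{j,l}=|(w_{j,l},\dots,w_{j,j})|$. Define the $j\times(j-1)$ lower trapezoidal matrix $O_j$ by
$$O_j[l,l]=\frac{R_{j,l+1}}{R_{j,l}},\qquad O_j[i,l]=-\frac{w_{j,i}w_{j,l}}{R_{j,l}R_{j,l+1}}\quad(i>l).$$
Its columns are an orthonormal basis of $w_j^\perp$. The column spaces of $O_N\cdots O_{k+1}$, for $1\le k<N$, therefore form a uniform flag: each is a uniform hyperplane in the next.

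Fix $k$, and let $x^{(k)}=e_k\in\mathbb R^k$ and $x^{(j)}=O_jx^{(j-1)}$. These are unit vectors whose first $k-1$ entries vanish. Column $k$ of the $L$-factor of the flag is $x^{(N)}/x^{(N)}_k$.

Put $J=N^{0.9}$ and condition on $w_{j,j}\ge\sqrt J$ for every $j$. This event has probability at least $2e^{-JN}$. By (T2), Gaussian tails and a union bound, with conditional probability $1-o(1)$ we have, for all $k<j$,
$$|w_{j,k}|\le\log N,\qquad R_{j,k+1}^2\ge \frac J2+j-k,\qquad \sum_{j'>k}\frac{w_{j',k}^2}{J/2+j'-k}\le1+\log\Big(1+\frac{2N}J\Big).$$
Fix absolute values of all the entries satisfying these bounds. The signs of the $w_{j,l}$ with $l<j$ remain independent and uniform. First,
$$\big(x_k^{(N)}\big)^{-2}=\prod_{j>k}\Big(1+\frac{w_{j,k}^2}{R_{j,k+1}^2}\Big)\le\frac{9N}J.$$
Next, for $k<i\le j$,
$$x_i^{(j)}=\frac{R_{j,i+1}}{R_{j,i}}x_i^{(j-1)}-w_{j,i}Z_{j,i},\qquad Z_{j,i}=\sum_{l<i}\frac{w_{j,l}\,x_l^{(j-1)}}{R_{j,l}R_{j,l+1}},$$
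where the first term is absent if $i=j$.

Take $p=3\log N$. Applying (T5) repeatedly, conditionally on the unit vector $x^{(j-1)}$, gives $\|Z_{j,i}\|_{L^p}\le\sqrt p\,(\log N)/w_{j,j}^2$. For $i<j$, the sign of $w_{j,i}$ is independent of $(x_i^{(j-1)},Z_{j,i})$. Another repeated application of (T5) gives
$$\|x_i^{(N)}\|_{L^p}^2\le\frac{p\log^2N}J+\frac{Np^2\log^4N}{J^2}.$$
By Markov's inequality, $|x_i^{(N)}|\le C\sqrt N(\log N)^3/J$ except with probability $e^{-p}=N^{-3}$. A union bound over $(i,k)$ shows that, with conditional probability $1-o(1)$, all multipliers are at most $CN(\log N)^3/J^{3/2}\le N^{-1/3}$ in absolute value. ∎

**Proposition 4.** For large $d$ there is a cone $\mathcal W=-\mathcal W\subset\mathbb R^d$ with the following properties. Let $\mathcal T$ be the set of $d\times(d-1)$ matrices whose multipliers all have absolute value less than $1$ and whose column space has its normal in $\mathcal W$.

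1. Every unit vector $w\in\mathcal W$ satisfies $0<|w_d|\le2^{-d+Cd^{12/13}}$.
2. $\gamma(\mathcal W)\ge2^{-d^2/2}e^{-Cd\log d}$.
3. $\gamma(\mathcal T)\ge e^{-2d^{1.9}}\gamma(\mathcal W)$.

*Proof.* Put $N=d-1$, $K=\lfloor N^{1/13}\rfloor$ and $\beta=1-1/K$. Partition $\{1,\dots,N\}$ into consecutive blocks $(a_{b-1},a_b]$, $1\le b\le B$, of sizes $k_b\in[K,2K]$.

*Step 1: a chain of mutually orthogonal Wilkinson blocks.* Start with $u_B=e_d$. For $b=B,\dots,1$ and $i$ in block $b$, define
$$\ell_i=e_i-\beta(e_{i+1}+\dots+e_{a_b}+u_b),$$
$$v_b=u_b+\sum_{i=a_{b-1}+1}^{a_b}\beta(1+\beta)^{a_b-i}e_i,\qquad u_{b-1}=\frac{v_b}{|v_b|}.$$
The unit vector $u_b$ is supported on coordinates greater than $a_b$. So $L_*=[\ell_1,\dots,\ell_N]$ is unit lower trapezoidal, with multipliers at most $\beta$ in absolute value.

Let $H_b$ be the span of the $\ell_i$ in block $b$. Summing a geometric series gives $H_b\perp v_b$. Thus the span of $u_b$ and the coordinate vectors of block $b$ is the orthogonal sum $H_b\oplus\mathbb Ru_{b-1}$. By downward induction, $\mathbb R^d=\mathbb Ru_0\oplus H_1\oplus\dots\oplus H_B$ orthogonally. In particular, $w^*=u_0$ is the normal to $L_*$.

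For $k\le2K$ we have $2^k/4\le(1+\beta)^k\le2^k$. Hence $2^{k_b-4}\le|v_b|\le(1+\beta)^{k_b}\le2^{k_b}$. For $i$ in block $b$ we have $w_i^*=\beta(1+\beta)^{a_b-i}/(|v_1|\cdots|v_b|)$, and $w_d^*=\prod_b|v_b|^{-1}$. Therefore
$$w_i^*\ge2^{-i-3}\quad(1\le i\le d),\qquad w_d^*\le2^{-N+4N/K}.\tag{5}$$

Let $\mathcal W$ consist of the nonzero multiples of the vectors $\Delta w^*$, where $\Delta$ is diagonal with entries in $[1,1+1/d]$. Property 1 follows from (5). The cone contains a box of volume $d^{-d}\prod_iw_i^*$ inside the ball of radius $2$, which gives property 2.

*Step 2: conditioning of the chain.* Every row of $L_*$ has $\ell_1$-norm at most $6K$. Indeed, row $j$ receives at most $2K$ from its own block, and at most $2K|u_b[j]|$ from a block with $a_b<j$. For these blocks, $|u_{b-1}[j]|\le|u_b[j]|/2$.

Next, the singular values of each block of columns lie in $[1/6,3K]$. The upper bound follows from the Frobenius norm. For the lower bound, take a combination of the $k=k_b$ columns with coefficients $x_1,\dots,x_k$. Let $s_i=x_1+\dots+x_i$, with $s_0=0$ and $s_{k+1}=s_k$. In the orthonormal basis formed by the block's coordinate vectors and $u_b$, this combination has coordinates $y_i=s_i-(1+\beta)s_{i-1}$, $1\le i\le k+1$. With $s=(s_1,\dots,s_k)$,
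$$|y|\ge(1+\beta-\sqrt2)|s|\ge|s|/3\ge|x|/6.$$
Consequently $L_*=QR$, where the columns of $Q$ are an orthonormal basis of $(w^*)^\perp$, and $R$ is upper triangular and block diagonal with $\|R\|\le3K$ and $\|R^{-1}\|\le6$.

*Step 3: a random flag in $(w^*)^\perp$.* Let $G$ be an $N\times N$ standard Gaussian matrix, and suppose the event of Lemma 3 holds. Write $R^{-1}L(G)R=I+F$. Then $F$ is block lower triangular, and each of its blocks has norm at most $\delta=36K^2N^{-1/3}<1/2$. In particular the leading principal minors of $I+F$ are nonzero, and
$$L(QG)=L_*\,L(I+F).$$

For $i$ in block $b$, let $\mathcal I=(a_{b-1},i]$. Let $z$, supported on $\mathcal I$, solve $(I+F)[\mathcal I,\mathcal I]z=e_i$. Then $|z|\le2$, and $(I+F)z$ is column $i$ of $L(I+F)$. Its entry in a row $j>i$ is $(Fz)_j$, which is at most $2\delta$ in absolute value.

Thus $L(QG)$ differs entrywise from $L_*$ by at most $12K\delta\le1/(2K)$. All multipliers of $QG$ are therefore at most $1-1/(2K)$ in absolute value.

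*Step 4: other normals.* On the same event, the multipliers of $\Delta^{-1}QG$ are at most $(1+1/d)(1-1/(2K))<1$ in absolute value. The matrix $\Delta^{-1}QG$ is a centered Gaussian element of the $N^2$-dimensional space of matrices with columns in $(\Delta w^*)^\perp$. Its covariance has condition number at most $(1+1/d)^2$.

By (T6), a uniform flag in $(\Delta w^*)^\perp$ has all multipliers below $1$ in absolute value with probability at least $e^{-d}e^{-N^{1.9}}$. A uniform flag in $\mathbb R^d$ consists of a uniform hyperplane and a uniform flag inside it. Integrating over the normal proves property 3. ∎

## 4. The covariance when $d$ rows remain

Throughout this section $d$ is large, $d\le n$, and $D=\min(n,d^9)$. All estimates are uniform in $n$.

**Lemma 5.** With probability at least $1-e^{-d^3}$,
$$\Big\|\frac nD\,\Pi_D[S,S]-I\Big\|\le\frac1d\qquad\text{for all }S\subset S_D\text{ with }|S|=d.\tag{6}$$

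*Proof.* This is trivial if $D=n$. Otherwise let $D_0=D$ and $D_{l+1}=\min(2D_l,n)$, stopping at $n$. Given $\mathcal F_{n-D_{l+1}}$, the set $S_{D_{l+1}}$ is known, and $W_{D_l}$ is a uniform subspace of $W_{D_{l+1}}$. By (T3), except with probability $CD_l^2e^{-c\sqrt{D_l}}$,
$$\frac{|\Pi_{D_l}v|^2}{D_l}\in(1\pm D_l^{-1/4})\frac{|\Pi_{D_{l+1}}v|^2}{D_{l+1}}$$
for all $v=e_i\pm e_j$ with $i,j\in S_{D_{l+1}}$.

The failure probabilities sum to at most $e^{-d^3}$. Multiplying over $l$ gives $\frac nD|\Pi_Dv|^2=(1+O(D^{-1/4}))|v|^2$ whenever $i,j\in S_D$. By polarization, the entries of the matrix in (6) are $O(d^{-9/4})$. Its norm is therefore $O(d^{-5/4})$. ∎

Now assume $d<n$. Let $\mu$ be the law of $\sqrt D$ times the top $d\times d$ block of a uniform $D\times d$ matrix with orthonormal columns. It is invariant under left multiplication by $O(d)$. Since $d<D$, these columns can be taken from a Haar matrix in $SO(D)$. So (T4) gives
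$$\mu(|f-\mathbb E_\mu f|\ge t)\le2e^{-ct^2}\tag{7}$$
for every $f$ that is 1-Lipschitz in Frobenius norm.

**Lemma 6.** Let $X\sim\mu$ and $\lambda=d^{0.94}$. Then:

1. $\Pr(\|X\|_F>2d)\le2e^{-cd^2}$.
2. $\mathbb E|\det X|^{-1/4}\le C^d$.
3. With probability $1-o(1)$ as $d\to\infty$, $\nu_\lambda(X)\le150\,d^{0.98}$.

*Proof.* The first claim follows from $\mathbb E\|X\|_F^2=d^2$ and (7). For the others, write $X=\sqrt D\,G_1(G^TG)^{-1/2}$, where $G$ is a $D\times d$ standard Gaussian matrix with top block $G_1$.

The variable $|\det G_1|$ is a product of independent variables $\chi_1,\dots,\chi_d$, so $\mathbb E|\det G_1|^{-1/2}\le C^d$. Hadamard's inequality gives $\mathbb E\det(G^TG)\le D^d$. The Cauchy–Schwarz and Jensen inequalities now give the second claim.

Let $q=\lceil d^{0.98}\rceil$. By (T1), with probability $1-o(1)$ we have $\|G\|\le3\sqrt D$, and the first $d-q$ columns of $G_1$ have least singular value at least $q/(4\sqrt d)$. Then all but $q$ singular values of $X$ are at least $q/(12\sqrt d)$. Hence $\nu_\lambda(X)\le q+144\lambda d^2/q^2$. ∎

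**Lemma 7.** Let $\mathcal A$ be a fixed set of matrices with $\mu(\mathcal A)\ge e^{-3d^{1.9}}$. With probability at least $1-e^{-d}$, both of the following hold:

1. $\Gamma_d=\widetilde X\widetilde X^T$ for some $d\times d$ matrix $\widetilde X$ within Frobenius distance $Cd^{0.95}$ of a member of $\mathcal A$.
2. $|\log\det\Gamma_d|\le Cd\log d$.

*Proof.* Condition on $\mathcal F_{n-D}$ and assume (6). For each $d$-subset $S\subset S_D$, take the polar decomposition
$$\sqrt{n/D}\;\Pi_D[S,:]=T_SO_S.$$
Here $\|T_S-I\|\le1/d$, and $O_S$ has orthonormal rows lying in $W_D$.

Let the columns of $H$ be a uniformly chosen orthonormal basis of $W_d$. Then $H$ is a uniform orthonormal $d$-frame in $W_D$. For each fixed $S$, the matrix $X_S=\sqrt D\,O_SH$ therefore has law $\mu$, and
$$n\Pi_d[S,S]=(T_SX_S)(T_SX_S)^T.$$

Apply (7) to $f=\operatorname{dist}_F(\cdot,\mathcal A)$. Since $f$ vanishes on $\mathcal A$, we get $\mathbb E_\mu f\le Cd^{0.95}$. A second application gives $f\le C'd^{0.95}$ except with probability $e^{-d^{1.9}}$.

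There are at most $d^{9d}$ sets $S$. By this estimate, Lemma 6, Markov's inequality and a union bound, with probability at least $1-e^{-2d}$ every $S$ satisfies
$$f(X_S)\le Cd^{0.95},\qquad\|X_S\|_F\le2d,\qquad|\det X_S|\ge e^{-Cd\log d}.$$
Take $S=S_d$ and $\widetilde X=T_SX_S$. Then $\|\widetilde X-X_S\|_F\le2$, and both claims follow from (4). ∎

We also need a time at which $\Gamma_d$ is not extremely close to singular.

**Lemma 8.** Let $d_0$ be large and $d_1=d_0+\lceil d_0^{0.99}\rceil<n$. There is a deterministic $d\in(d_0,d_1]$ such that
$$\Pr\big(\log\|\Gamma_d^{-1}\|\le Cd^{0.01}\log d\big)\ge\frac1{2d}.$$

*Proof.* Let $k=n-d$, and write the next column of the remaining block as $y=\Sigma_k^{1/2}g$ with $g$ standard Gaussian. We use the determinant recursion proved in [SY]:
$$\det\Sigma_{k+1}=\det\Sigma_k\cdot\frac{y^T\Sigma_k^{-1}y}{\|y\|_\infty^2}.$$
If $v$ is a top unit eigenvector of $\Sigma_k$, it gives
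$$\frac{\det\Gamma_{d-1}}{\det\Gamma_d}=\frac{\|y\|_\infty^2}{n|g|^2}\ge\|\Gamma_d^{-1}\|\,\frac{\langle g,v\rangle^2}{d|g|^2}.$$
Except with probability $O(d^{-2})$, we have $|\langle g,v\rangle|\ge d^{-2}$ and $|g|^2\le d^3$. The ratio is then at least $d^{-8}\|\Gamma_d^{-1}\|$.

Multiply over $d\in(d_0,d_1]$ and apply Lemma 7(2) at both endpoints. With probability at least $1/2$,
$$\sum_{d=d_0+1}^{d_1}\log\|\Gamma_d^{-1}\|\le Cd_0\log d_0.$$
On this event some summand is at most $Cd_0^{0.01}\log d_0$. There are at most $d_0$ summands, so one of them satisfies this bound with probability at least $1/(2d_0)$. ∎

## 5. Proof of Theorem 1(a)

Let $d_0=\lceil m+m^{0.99}\rceil$. Then $d_1<m+3m^{0.99}\le n$. Take $d$ from Lemma 8, take $\mathcal W,\mathcal T$ from Proposition 4, and put $\lambda=d^{0.94}$.

*Step 1: a rotation-invariant model.* Let $X\sim\mu$, let $G$ be an independent $d\times(d-1)$ standard Gaussian matrix, and set $Y=(XX^T+\lambda I)^{-1/2}G$. Let $\mathcal E$ be the event
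$$\|X\|_F\le2d,\qquad\nu_\lambda(X)\le150\,d^{0.98},\qquad\|(XX^T+\lambda I)^{1/2}Y\|\le3\sqrt d.\tag{8}$$
By Lemma 6 and (T1), $\Pr(\mathcal E)\ge1/2$.

Both $\mathcal E$ and the law of $(X,Y)$ are invariant under $(X,Y)\mapsto(OX,OY)$ for $O\in O(d)$. Given $\mathcal E$, the flag of $Y$ is therefore uniform. Hence $p(X)=\Pr(\mathcal E,\ Y\in\mathcal T\mid X)$ satisfies
$$\mathbb E_\mu p\ge\gamma(\mathcal T)/2.$$

Given $X$, the normal line to $Y$ is distributed as the span of a $N(0,XX^T+\lambda I)$ vector. If $p(X)>0$, this covariance has condition number at most $5d^2$. So (T6) gives
$$p(X)\le(5d^2)^{d/2}\gamma(\mathcal W).$$
The last two displays and Proposition 4(3) show that $\mathcal A=\{X:p(X)\ge\gamma(\mathcal T)/4\}$ satisfies
$$\mu(\mathcal A)\ge\frac{\gamma(\mathcal T)}{4(5d^2)^{d/2}\gamma(\mathcal W)}\ge e^{-3d^{1.9}}.$$
The main cost $\gamma(\mathcal W)$ has cancelled, so Lemma 7 applies to $\mathcal A$.

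*Step 2: comparison with GEPP.* By Lemmas 7 and 8, with probability at least $1/(4d)$ there are $\widetilde X$ and $X\in\mathcal A$ with
$$\Gamma_d=\widetilde X\widetilde X^T,\qquad\|\widetilde X-X\|_F\le Cd^{0.95},\qquad\log\|\Gamma_d^{-1}\|\le Cd^{0.01}\log d.$$
Fix such a realization of the first $n-d$ columns, and such matrices $\widetilde X,X$.

The first $d-1$ columns of the remaining block, divided by $\sqrt n$, form a matrix $Y'$ with independent $N(0,\Gamma_d^{-1})$ columns. Let $f'$ be its density, and let $f_X$ be the density of the model matrix $Y$ given $X$. Then
$$\log\frac{f'(Y)}{f_X(Y)}\ge-\frac{d-1}2\big(\varphi_\lambda(X)-\log\det\Gamma_d\big)-\frac12\big(\|\widetilde X^TY\|_F^2-\|X^TY\|_F^2\big).$$

We bound the two terms. Since $X\in\mathcal A$, it satisfies the first two conditions of (8). The functions $\varphi_\lambda$ and $\nu_\lambda$ are $d^{0.03}$-Lipschitz, so each changes by at most $Cd^{0.98}$ between $X$ and $\widetilde X$. Applying (3) to $\widetilde X$ gives
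$$\varphi_\lambda(X)-\log\det\Gamma_d\le Cd^{0.99}\log d.$$
If $Y$ satisfies the third condition of (8), then $\|X^TY\|_F\le3d$ and $\|Y\|\le3d^{0.03}$. Hence $\|(\widetilde X-X)^TY\|_F\le Cd^{0.98}$, and
$$\|\widetilde X^TY\|_F^2-\|X^TY\|_F^2\le Cd^{1.98}.$$
Integrating over those $Y\in\mathcal T$ that satisfy (8), and using Proposition 4, we obtain
$$\Pr(Y'\in\mathcal T\mid\mathcal F_{n-d})\ge e^{-Cd^{1.99}\log d}\,p(X)\ge2^{-d^2/2}e^{-C'd^{1.99}\log d}.$$

*Step 3: the last pivot.* If $Y'\in\mathcal T$, GEPP takes the remaining rows in their listed order. Then $u_{nn}=\langle w,z\rangle/w_d$, where $w\in\mathcal W$ is the unit normal to $Y'$ and $z$ is the last column of the remaining block.

Conditionally, $z\sim N(0,n\Gamma_d^{-1})$ is independent of $Y'$, and $\|\Gamma_d\|\le\|\widetilde X\|_F^2\le9d^2$. So $u_{nn}$ is a centered Gaussian with standard deviation at least $\sqrt n/(3d|w_d|)$. Its absolute value exceeds half this number with probability at least $1/2$. Proposition 4(1) now gives
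$$\Pr\big(|u_{nn}|\ge\sqrt n\,2^{d-Cd^{12/13}}\big)\ge2^{-d^2/2}e^{-Cd^{1.99}\log d}.\tag{9}$$

Finally, $\max|a_{ij}|\le2\sqrt{\log n}+2d\le4d\sqrt{\log n}$ except with probability $2e^{-2d^2}$. This is less than half the right side of (9). Since $m+m^{0.99}\le d\le m+3m^{0.99}$, we have $2^{d-Cd^{12/13}}\ge4d\,2^m$ and $d^2=m^2+O(m^{1.99})$. Both assertions of (a) follow. ∎

## 6. The upper bounds

For $1\le k\le n$, let $\sigma_k$ be the largest row norm of $E_{k-1}$. The multipliers of GEPP are at most $1$ in absolute value, so
$$\sigma_1=1,\qquad\sigma_{k+1}\le2\sigma_k.\tag{10}$$

Let $A_j$ be the $j\times j$ submatrix of $A$ on the first $j$ pivot rows and the first $j$ columns. We will use the following *deletion argument*. If row $i$ is not among the first $j$ pivot rows, then those rows coincide with the first $j$ pivot rows of the matrix with row $i$ deleted. The latter are independent of row $i$. So an estimate for an independent Gaussian row holds for all rows unpivoted at time $j$, at the price of a factor $n$ in the failure probability.

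### 6.1 Small singular values of the pivot submatrices

The small singular values of $A_j$ are also central in [HT] and [U]. We control them by a resolvent barrier argument in the spirit of [BSS].

**Lemma 9.** Let $t\ge1$. With probability at least $1-Cn^3e^{-t}$, for all $0\le j<n$,
$$\nu_{1/n}(A_j)\le Ct,\qquad\varphi_{1/n}(A_{j+1})-\varphi_{1/n}(A_j)\le\log(Ct^2n).$$

*Proof.* Obtain $A_{j+1}$ by first appending a column, $B=[A_j\ \ b]$, and then a row $a^T$. For $\lambda>0$, put
$$R=\lambda(A_jA_j^T+\lambda I)^{-1},\qquad R'=\lambda(B^TB+\lambda I)^{-1}.$$
The Sherman–Morrison formula and the matrix determinant lemma give
$$\nu_\lambda(A_{j+1})=\nu_\lambda(A_j)+1-\frac{b^TR^2b}{\lambda+b^TRb}-\frac{a^TR'^2a}{\lambda+a^TR'a},\tag{11}$$
$$\varphi_\lambda(A_{j+1})-\varphi_\lambda(A_j)=\log\frac{(\lambda+b^TRb)(\lambda+a^TR'a)}{\lambda}.\tag{12}$$
By interlacing, $|\operatorname{tr}R'^s-\operatorname{tr}R^s|\le1$ for $s=1,2$.

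Given $\mathcal F_j$, the vector $b$ is standard Gaussian. For $a$ we use the deletion argument. Fix any list of at most $n+1$ values of $\lambda$. By (T2), with probability at least $1-Cn^3e^{-t}$, each of the four quadratic forms $g^TZg$ in (11) satisfies
$$|g^TZg-\operatorname{tr}Z|\le2\sqrt{t\operatorname{tr}Z}+2t\tag{13}$$
for all $j$ and all listed $\lambda$. We work on this event, with the list consisting of $1/n$ and the numbers $\lambda_q$ below.

Let $\Lambda$ be an absolute constant to be chosen, and let $\kappa>0$ be a sufficiently small constant with $2\Lambda\kappa\le1$. Put $q_0=\lceil t/\kappa^2\rceil$. If $q_0\ge n$, the first claim is trivial. Otherwise, for $q_0\le q<n$, define
$$\epsilon_q=\sqrt{\frac tq}+\frac{\kappa q}n,\qquad\theta_q=\frac{2+\Lambda\epsilon_q}q,\qquad\lambda_n=\kappa n,\qquad\lambda_q=(1-\theta_q)\lambda_{q+1}.$$
Note that $\epsilon_q\le2\kappa$ and $\sum_q\epsilon_q/q\le4\kappa$. Since $1-2/q\le q^2/(q+1)^2$, we have $\lambda_q\le\kappa q^2/n\le\epsilon_qq$. Since $\log(1-\theta_q)\ge-\theta_q-\theta_q^2$, we also have $\lambda_{q_0}\ge c\kappa q_0^2/n$, with $c$ independent of $\kappa$ and $\Lambda$. For small $\kappa$ this gives $\lambda_{q_0}\ge1/n$.

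We prove by induction on $j$ that
$$\nu_{\lambda_q}(A_j)\le q\qquad(q_0\le q\le n).\tag{14}$$
The cases $j=0$ and $q=n$ are trivial. Assume (14) for $j$, fix $q<n$, and take $\lambda=\lambda_q$. Write $\nu=\operatorname{tr}R=\nu_\lambda(A_j)$ and $v=(\nu-\operatorname{tr}R^2)/q$.

If $\nu\le q-1$, then (11) gives the claim for $j+1$. Otherwise $q-1<\nu\le q$. By (13), both numerators in (11) are at least $\operatorname{tr}R^2-C\epsilon_qq$, and both denominators are at most $q(1+C\epsilon_q)$. Since $1/q\le\epsilon_q$, it follows that
$$\nu_\lambda(A_{j+1})\le\nu-1+2v+C_1\epsilon_q,\tag{15}$$
where $C_1$ does not depend on $\kappa$ or $\Lambda$. Choose $\Lambda=4C_1$, so that $C_1\epsilon_q\le1/4$.

If $v\le1/4$, the right side of (15) is at most $q$. Suppose $v>1/4$. Replacing $\lambda_q$ by $\lambda_{q+1}$ changes an eigenvalue $x$ of $R$ to $x/(1-\theta_q(1-x))\ge x+\theta_qx(1-x)$. The induction hypothesis at $q+1$ therefore gives
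$$q+1\ge\nu+(2+\Lambda\epsilon_q)v\ge\nu+2v+C_1\epsilon_q.$$
Again the right side of (15) is at most $q$. This proves (14).

As $\nu_\lambda$ increases with $\lambda$, we obtain $\nu_{1/n}(A_j)\le q_0\le Ct$. The second claim follows from the first, together with (12) and (13) at $\lambda=1/n$. ∎

### 6.2 Proof of Theorem 1(b)

Let $r$ be a large integer with $\sqrt{\log n}\le r\le n$, and put $t=5r^2$. We will show that
$$\Pr\big(\rho>\sqrt n\,2^re^{C\log^2r}\big)\le n\,2^{-r^2/2}.\tag{16}$$

Let $p_k=|u_{kk}|$ and $\xi_k=\max\{0,\log(\sigma_k/p_k)\}$. Given $\mathcal F_{k-1}$, one of the candidates for the $k$th pivot is $N(0,\sigma_k^2)$. Hence
$$\Pr(\xi_k>s\mid\mathcal F_{k-1})\le e^{-s},\qquad\mathbb E(e^{\theta\xi_k}\mid\mathcal F_{k-1})\le\frac1{1-\theta}\quad(0\le\theta<1).\tag{17}$$

Let $\mathcal G$ be the event that the conclusions of Lemma 9 hold and that:

- for all $k$, every entry of the block remaining after $k-1$ steps is at most $\sqrt{2t}\,\sigma_k$ in absolute value;
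- $\xi_k\le t$ for all $k$;
- $\|A_j^{-1}\|\le e^t\sigma_{j+1}$ for all $1\le j<n$.

Then $\Pr(\mathcal G^c)\le Cn^3e^{-t}\le Ce^{-2r^2}$. The first two items follow from Gaussian tails and (17). For the third, let $a^T$ be the first $j$ entries of a row unpivoted at time $j$. The corresponding row of $E_j$ contains $-a^TA_j^{-1}$, so $|a^TA_j^{-1}|\le\sigma_{j+1}$. By the deletion argument, $|a^TA_j^{-1}|\ge e^{-t}\|A_j^{-1}\|$ except with probability $ne^{-t}$.

*Step 1: a recursion for the pivots.* We adapt Wilkinson's argument for complete pivoting [W]. Work on $\mathcal G$, and fix $1\le s\le M\le k$. Put
$$\psi_j=\frac1j\sum_{i=0}^{j-1}\log p_{k-i},\qquad h=\frac12\log(2tM).$$
The product $p_{k-j+1}\cdots p_k$ is the absolute value of a $j\times j$ minor of the block remaining after $k-j$ steps. For $j\le M$, Hadamard's inequality gives
$$\psi_j\le\log\sigma_{k-j+1}+h\le\log p_{k-j+1}+\xi_{k-j+1}+h.\tag{18}$$
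Since $i(\psi_i-\psi_{i+1})=\psi_{i+1}-\log p_{k-i}$, we get $\psi_i-\psi_{i+1}\le(\xi_{k-i}+h)/i$ for $1\le i<M$.

On the other hand, (10) gives $\log p_{k-i}\ge\log\sigma_k-i\log2-\xi_{k-i}$. Average this over $0\le i<s$, and sum the preceding inequality over $s\le i<M$. The result is
$$\log\sigma_k\le\psi_M+\frac{s-1}2\log2+h(1+\log M)+\sum_{i=0}^{M-1}\frac{\xi_{k-i}}{\max(i,s)}.\tag{19}$$

*Step 2: bounding the long average.* First take $s=1$ and $M=k$. By (18), $\psi_k\le\frac12\log(2tn)$. Since $\log n\le t$, inequality (19) gives $\log\sigma_k\le Ct^2$ for every $k$. Therefore $\log\|A_j^{-1}\|\le Ct^2$ for every $1\le j<n$.

Now let $k\ge r$, and take $s=r$ and $M=\min(k,t^3)$. We claim that
$$\psi_M\le\log(Ct\sqrt n).$$
We have just shown this when $M=k$. Otherwise $M=t^3$, and (3) and Lemma 9 give
$$2M\psi_M=\log\frac{(\det A_k)^2}{(\det A_{k-M})^2}\le\varphi_{1/n}(A_k)-\varphi_{1/n}(A_{k-M})+Ct^3\le M\log(Ct^2n)+CM,$$
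which proves the claim. Thus, on $\mathcal G$,
$$\log\frac{\sigma_k}{\sqrt n}\le\frac{r-1}2\log2+C\log^2r+\Xi_k,\qquad\Xi_k=\sum_{i=0}^{M-1}\frac{\xi_{k-i}}{\max(i,r)}.\tag{20}$$

*Step 3: the tail.* Without conditioning on $\mathcal G$, successive applications of (17) give
$$\mathbb Ee^{(r-1)\Xi_k}\le r^r\prod_{i=r}^{M-1}\frac i{i-r+1}=r^r\binom{M-1}{r-1}\le t^{6r}.$$
By Markov's inequality,
$$\Pr\Big(\Xi_k>\frac{r+1}2\log2+12\log t\Big)\le\frac12\,2^{-r^2/2}.$$
For $k<r$ we have $\sigma_k\le2^r$ by (10). A union bound over $k$, together with (20) and the first item of $\mathcal G$, shows that $\max|u_{ij}|\le\sqrt n\,2^re^{C\log^2r}$ except with probability $\frac n2\,2^{-r^2/2}+Ce^{-2r^2}$. Also, $\Pr(\max|a_{ij}|<1/4)\le5^{-n^2}\le5^{-r^2}$. This proves (16).

Given $m$, take $r=\lfloor m-C'\log^2m\rfloor$ with $C'$ sufficiently large. If $r^2<\log n$, the bound in (b) exceeds $1$. If $r>n$, the event in (b) is empty. Otherwise $\sqrt{\log n}\le r$, so the threshold in (16) is less than $2^m\sqrt{n/\log n}$. Since $r^2\ge m^2-O(m\log^2m)$, part (b) follows. ∎

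### 6.3 Proof of Theorem 1(c)

We combine Trefethen's observation with Lemma 5. Put $r=\lfloor m-\log_2(2m)\rfloor$. Given $\mathcal F_{n-1}$, we have $u_{nn}\sim N(0,\sigma_n^2)$, so $\Pr(|u_{nn}|\ge2r\sigma_n)\le2e^{-2r^2}$. It suffices to bound $\Pr(\sigma_n\ge2^r\sqrt n)$, and by (10) we may assume $r\le n$.

The row vector $E_{n-1}$ spans $W_1$, has norm $\sigma_n$, and is a permutation of the last row of $L^{-1}$. Back substitution gives $|L^{-1}[n,n-j]|\le2^j$. So if $\sigma_n\ge2^r\sqrt n$, a unit vector $v$ spanning $W_1$ has distinct coordinates $i_0,\dots,i_{r-1}\in S_r$ with $\sqrt n\,|v_{i_j}|\le2^{j-r}$.

Apply Lemma 5 with $d=r$, condition on $\mathcal F_{n-D}$, and assume (6). The line $W_1$ is uniform in $W_D$, so we may write $v=g/|g|$ with $g$ standard Gaussian in $W_D$. By (T1), $|g|\le3r\sqrt D$ except with probability $e^{-2r^2}$. In that case $\sqrt{n/D}\,|g_{i_j}|\le3r\,2^{j-r}$ for all $j$.

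By (6), any fixed $r$ distinct coordinates of $\sqrt{n/D}\,g$ in $S_D$ have joint density at most $1$. A union bound over at most $D^r\le r^{9r}$ ordered tuples gives
$$\Pr(\sigma_n\ge2^r\sqrt n)\le r^{9r}(6r)^r2^{-r(r+1)/2}+e^{-2r^2}+e^{-r^3}.$$
Since $r=m-O(\log m)$, part (c) follows. ∎
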